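\documentclass[a4paper,10pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage{tikz-cd}
\usepackage[colorlinks=true, citecolor=blue, linkcolor=blue, urlcolor=blue]{hyperref}

\swapnumbers
\numberwithin{equation}{section}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{const}[equation]{Construction}
\newtheorem{defn}[equation]{Definition}

\renewcommand{\phi}{\varphi}
\renewcommand{\theta}{\vartheta}

\newcommand{\bbI}{\mathbb{I}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bfK}{\mathbf{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
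\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}

\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Idem}{Idem}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gl}{Gl}
\DeclareMathOperator{\Cone}{Cone}

\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\catperf}{\mathrm{Cat}^{\mathrm{perf}}_\infty}
\newcommand{\mloc}{\mathcal{M}_{\mathrm{loc}}}
\newcommand{\mfin}{\mathcal{M}_{\mathrm{fin}}}
\newcommand{\mdbl}{\mathcal{M}_{\mathrm{dbl}}}
\newcommand{\uloc}{\mathcal{U}_{\mathrm{loc}}}

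\title[Higher and negative $K$--theory via finite diagrams]{Higher and negative $K$--theory of stable $\infty$--categories via finite diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every integer shift of a localizing invariant is computed by evaluating the invariant on the exact functors out of a fixed compact stable $\infty$--category.
In particular, every higher or negative $K$--group is naturally the Grothendieck group of a category of diagrams of a fixed finite shape.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Grayson \cite{Gra12} expressed the higher $K$--groups of an exact category through binary acyclic complexes.
Kasprowski and Winges \cite[Theorem~1.1]{KW} lifted this description to the $\infty$--category $\mloc$ of localizing motives of Blumberg--Gepner--Tabuada \cite{BGT13}:
for a stable $\infty$--category $\cC$, the cofiber of the diagonal map $\uloc(F^q\cC) \to \uloc(B^q\cC)$ from acyclic to binary acyclic complexes is naturally equivalent to $\Omega\uloc(\cC)$.
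The complexes in this theorem have arbitrary finite length.
For complexes of bounded length they obtain a weaker conclusion, namely that $K_1(\cC)$ is a natural retract of the group defined by complexes of length~$7$ \cite[Theorem~1.2]{KW}.

In this article we construct a model which has bounded size and yet gives an equivalence.
It consists of a single category, and it exists for negative shifts as well.
Let $\catperf$ be the $\infty$--category of small idempotent complete stable $\infty$--categories, and write $\Fun$ for exact functors.
The compact objects of $\catperf$ are the retracts of the categories presented by finitely many objects, morphisms and homotopies.
If $\cA$ is compact, an object of $\Fun(\cA,\cC)$ can therefore be thought of as a diagram in $\cC$ of a fixed finite shape, and $\Fun(\cA,-)$ preserves all limits and filtered colimits.

\begin{thm}\label{thm:main}
For every $n \in \bbZ$ there is a compact object $\cA_n \in \catperf$ with the following property.
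For every localizing invariant $E$, not necessarily preserving filtered colimits, there is an equivalence
\[ E(\Fun(\cA_n,\cC)) \simeq \Omega^n E(\cC) \]
which is natural in $\cC \in \catperf$.
In particular, $\uloc(\Fun(\cA_n,\cC)) \simeq \Omega^n\uloc(\cC)$.
\end{thm}

The finiteness condition cannot be strengthened to dualizability: for $n \neq 0$, no smooth and proper category has this property (Proposition~\ref{prop:optimal}).
For non-connective $K$--theory, the theorem yields a presentation in which additivity is the only relation.

\begin{cor}\label{cor:presentation}
For every $n \in \bbZ$ there is a class $\xi_n \in K_n(\cA_n)$ such that
\[ K_0(\Fun(\cA_n,\cC)) \to K_n(\cC), \qquad [f] \mapsto f_*\xi_n, \]
is an isomorphism for every $\cC \in \catperf$.
\end{cor}

For exact categories, presentations by complexes of bounded size are due to Kasprowski--K\"ock--Winges \cite{KKW} for $K_1$ and to K\"ock \cite{Koe26} for all $n \geq 1$.
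Besides additivity, they involve relations for diagonal complexes and for ladders.
In the stable setting, Ramzi--Sosnilo--Winges \cite{RSW25} use the Grayson construction to realize $\Omega\uloc(\cC)$ as the motive of a category, and $\Sigma\uloc(\cC)$ is the motive of a quotient of $\Ind(\cC)^\kappa$ \cite[Section~9.1]{BGT13}.
The first construction rests on complexes of arbitrary length and the second on infinite sums.

One may ask which motives can take the place of the shifts of the unit.
Put $\cA^* := \Fun(\cA,\Sp^\omega)$.
We call a compact category $\cA$ a \emph{finite model} for a motive $M$ if $\uloc(\cA^*) \simeq M$ and if $\uloc$ inverts the canonical functor $\cA^* \otimes \cC \to \Fun(\cA,\cC)$ for every $\cC$.
In this case $\uloc(\Fun(\cA,\cC)) \simeq M \otimes \uloc(\cC)$ naturally in $\cC$.

\begin{thm}\label{thm:models}
The motives which admit a finite model form a stable subcategory $\mfin \subseteq \mloc$ which is closed under tensor products.
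Every motive in $\mfin$ is dualizable.
Conversely, $M \oplus \Omega M$ lies in $\mfin$ for every dualizable motive $M$.
\end{thm}

Thus the dualizable motives are exactly the retracts of motives with a finite model.
We do not know whether the retracts are needed; see Remark~\ref{rem:wall} for the remaining obstruction.

The main step is the construction of a finite path object in Section~\ref{sec:loop}.
This is a compact category $\cZ$ with an object $\zeta$ such that evaluation at $\zeta$ is a Karoubi projection $\Fun(\cZ,\cC) \to \cC$ whose source has trivial localizing invariants.
An Eilenberg swindle cannot be the reason for this vanishing, because $\cZ^*$ has finite mapping spectra.
We use a \emph{phantom} instead, that is, a non-zero smooth and proper category with trivial invariants.
Phantoms were discovered in algebraic geometry \cite{GO13,BGKS15}.
Krah \cite{Kra24} found one as the orthogonal of a non-full exceptional collection of maximal length in a category with a full one, and Liu--Shen \cite{LS26} give small algebraic examples of this kind in characteristic zero.
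We need a phantom over the sphere spectrum with an additional property, and construct one of the same kind directly.
Both the phantom and $\cZ$ come from the gluing construction of Section~\ref{sec:gluing}, combined with Thomason's theorem on dense subcategories \cite{Tho97}.
Theorem~\ref{thm:models} and the case $n<0$ of Theorem~\ref{thm:main} are proved in Section~\ref{sec:models}, where we borrow the use of trace-class functors from Efimov \cite{Efi25}.

\section{Localizing invariants and compact stable \texorpdfstring{$\infty$}{infinity}--categories}\label{sec:prelim}

From now on, \emph{category} means an object of $\catperf$, and functors between categories are exact.
The $\infty$--category $\catperf$ is compactly generated and closed symmetric monoidal, with unit $\one := \Sp^\omega$ and internal hom $\Fun$ \cite[Section~3.1 and Corollary~4.25]{BGT13}.
We identify an object of $\cX$ with a functor $\one \to \cX$, and write $\map$ for mapping spectra.
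Every element of $K_0(\cX)$ is the class of an object.

\subsection{Localizing invariants}

\begin{defn}
A functor $q \colon \cX \to \cY$ is a \emph{Karoubi projection} if it induces an equivalence $\Idem(\cX/\ker q) \simeq \cY$.
Equivalently, $q$ is initial among the functors which annihilate some given set of objects of $\cX$.
We then call $\ker q \to \cX \to \cY$ an \emph{exact sequence}.
\end{defn}

Karoubi projections are closed under composition and under pullback along arbitrary functors, and tensoring with a category preserves exact sequences; see \cite[Section~5]{BGT13} and \cite[Appendix~A]{CDH}.
The essential image of a Karoubi projection is a dense stable subcategory.
By Thomason's theorem \cite[Theorem~2.1]{Tho97}, an object lies in a dense stable subcategory if and only if its class lies in the image of $K_0$ of that subcategory.
We mostly use the following special case.

\begin{lem}[Thomason]\label{lem:thomason}
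If $q \colon \cX \to \cY$ is a Karoubi projection and $[y] = 0$ in $K_0(\cY)$, then $y \simeq q(x)$ for some $x \in \cX$.
\end{lem}

\begin{defn}
A \emph{localizing invariant} is a functor $E$ from $\catperf$ to a stable $\infty$--category which preserves the zero object and sends exact sequences to fiber sequences.
\end{defn}

If $E$ is a localizing invariant, then so is $E(- \otimes \cC)$.
Moreover, $E$ preserves pullback squares in which one leg is a Karoubi projection, since the two projections in such a square have the same kernel.
By additivity, $E(f)$ depends up to homotopy only on the class $[f] \in K_0(\Fun(\cX,\cY))$, and it depends additively on this class.

Let $\uloc \colon \catperf \to \mloc$ be the universal localizing invariant preserving filtered colimits \cite[Theorem~8.7]{BGT13}.

\begin{thm}\label{thm:uloc}\leavevmode
\begin{enumerate}
 \item The functor $\uloc$ is symmetric monoidal and essentially surjective \cite[Theorem~1.5]{RSW25}.
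 \item The unit $\bbI := \uloc(\one)$ is compact, and $\map(\bbI,\uloc(\cC))$ is the non-connective $K$--theory spectrum $\bfK(\cC)$ \cite[Theorem~9.8]{BGT13}.
 On $\pi_0$, the class $[x] \in K_0(\cC)$ corresponds to $\uloc(x)$.
\end{enumerate}
\end{thm}

\subsection{Finiteness conditions and bimodules}

A category $\cA$ is compact if and only if $\Fun(\cA,-)$ preserves filtered colimits.
Hence compact categories are closed under finite colimits and tensor products.
A category is \emph{proper} if all its mapping spectra are finite.
In a proper category, $\chi(x,x')$ denotes the Euler characteristic of $\map(x,x')$.
For any $\cA$ and $\cC$ there is a functor
\[ \theta \colon \cA^* \otimes \cC \to \Fun(\cA,\cC), \qquad p \boxtimes c \mapsto p(-) \otimes c. \]
The category $\cA$ is \emph{dualizable} if $\theta$ is an equivalence for all $\cC$.
This is equivalent to being smooth and proper, and it implies that the Yoneda embeddings $\cA^\op \to \cA^*$ and $\cA \to (\cA^\op)^*$ are equivalences \cite[Theorem~3.7]{BGT13}.
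Dualizable categories are compact, and they are closed under retracts.

A \emph{bimodule} from $\cY_2$ to $\cY_1$ is a colimit-preserving functor $\Ind(\cY_2) \to \Ind(\cY_1)$.
Bimodules form the $\infty$--category $\Ind(\cY_1 \otimes \cY_2^\op)$, where $y_1 \boxtimes y_2$ corresponds to $\map(y_2,-) \otimes y_1$.
A bimodule is \emph{perfect} if it lies in $\cY_1 \otimes \cY_2^\op$.
If $\cY_2$ is proper, every perfect bimodule restricts to a functor $\cY_2 \to \cY_1$.

We regard a functor $f$ between categories as a bimodule by $\Ind$-extension.
Its right adjoint $f^R$ preserves colimits, so it is again a bimodule.
For functors $f_\ell \colon \cY_\ell \to \cY_\ell'$ and a bimodule $\phi$ from $\cY_2$ to $\cY_1$, we have $(f_1 \otimes f_2^\op)(\phi) \simeq f_1 \phi f_2^R$.
Precomposition with $f^R$ is left adjoint to precomposition with $f$:
\begin{equation}\label{eq:mate}
 \Map(\phi f^R, \phi') \simeq \Map(\phi, \phi' f).
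\end{equation}
If the source of $f$ is dualizable and its target is proper, then $f^R$ preserves compact objects, because $\map(f(-),d)$ is representable for every object $d$ of the target.

\begin{lem}\label{lem:adjoints}
Let $\cX$ be dualizable, let $q \colon \cX \to \cY$ be a Karoubi projection, and let $r \colon \cY \to \one$ be a functor.
Then there are $x^L, x^R \in \cX$ with
\[ rq \simeq \map(x^L,-), \qquad \map(rq(-),\bbS) \simeq \map(-,x^R). \]
They satisfy $r \simeq \map(qx^L,-)$ and $r^R(\bbS) \simeq qx^R$.
\end{lem}
\begin{proof}
The objects exist by dualizability.
They are left and right orthogonal to $\ker q$, respectively.
Hence $\map(qx^L,qx) \simeq \map(x^L,x)$ and $\map(qx,qx^R) \simeq \map(x,x^R)$ for all $x \in \cX$.
The claim follows since exact functors on $\cY$ or $\cY^\op$ are determined by their restrictions along $q$.
\end{proof}

\section{Gluing along bimodules}\label{sec:gluing}

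We first recall the gluing of two categories along a bimodule.
Lemmas~\ref{lem:universal}--\ref{lem:quotient} are standard in substance; see \cite{CDW} for a general treatment of the first.

\begin{defn}
Let $\phi$ be a bimodule from $\cY_2$ to $\cY_1$.
Let $\cG$ be the presentable stable $\infty$--category of triples $(y_1,y_2,m)$ with $y_\ell \in \Ind(\cY_\ell)$ and $m \colon \phi y_2 \to y_1$.
The \emph{gluing} $\Gl(\phi)$ is the category of compact objects in $\cG$.
\end{defn}

The two projections from $\cG$ preserve colimits and are jointly conservative.
Their left adjoints are $i_1(y) = (y,0,0)$ and $i_2(y) = (\phi y,y,\id)$.
These restrict to fully faithful functors $i_\ell \colon \cY_\ell \to \Gl(\phi)$ whose images generate $\cG$, and
\begin{equation}\label{eq:homs}
 \map(i_1y_1,i_2y_2) \simeq \map(y_1,\phi y_2), \qquad \map(i_2y_2,i_1y_1) \simeq 0.
\end{equation}
There are cofiber sequences $i_2y_2 \to (y_1,y_2,m) \to i_1\cofib(m)$.
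It follows that a triple is compact if and only if $y_2$ and $\cofib(m)$ are compact.
The sequence $\cY_1 \to \Gl(\phi) \to \cY_2$ is exact and split by $i_2$, so every localizing invariant $E$ satisfies
\begin{equation}\label{eq:split}
 (i_1,i_2) \colon E(\cY_1) \oplus E(\cY_2) \xrightarrow{\ \simeq\ } E(\Gl(\phi)).
\end{equation}

\begin{lem}\label{lem:universal}
Restriction along $i_1$ and $i_2$ identifies $\Fun(\Gl(\phi),\cC)$ with the category of triples $(f_1,f_2,\mu)$, where $f_\ell \in \Fun(\cY_\ell,\cC)$ and $\mu \colon f_1\phi \to f_2$ is a map of bimodules.
The functor belonging to such a triple sends $(y_1,y_2,m)$ to the pushout of $f_1y_1 \leftarrow f_1\phi y_2 \to f_2y_2$.
\end{lem}
\begin{proof}
Let $\phi'$ be the right adjoint of $\phi$.
Then $\cG$ is also the $\infty$--category of triples $(y_1,y_2,y_2 \to \phi' y_1)$, and its limits are computed componentwise.
So a right adjoint functor $\Ind(\cC) \to \cG$ consists of right adjoints $g_\ell \colon \Ind(\cC) \to \Ind(\cY_\ell)$ and a transformation $g_2 \to \phi' g_1$.
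Passing to left adjoints, we see that colimit-preserving functors $\cG \to \Ind(\cC)$ are triples $(f_1,f_2,f_1\phi \to f_2)$.
Such a functor preserves compact objects if and only if $f_1$ and $f_2$ do.
The formula holds since $(y_1,y_2,m)$ is the pushout of $i_1y_1 \leftarrow i_1\phi y_2 \to i_2y_2$.
\end{proof}

\begin{lem}\label{lem:finiteness}
Let $g \colon \cY_2 \to \cY_1$ be a functor.
Then $\Fun(\Gl(g),\cC) \simeq \Gl(g^*)$ naturally in $\cC$, where $g^* \colon \Fun(\cY_1,\cC) \to \Fun(\cY_2,\cC)$ is the restriction.
If $\cY_1$ and $\cY_2$ are both compact, both dualizable or both proper, then so is $\Gl(g)$.
\end{lem}
\begin{proof}
The gluing along a functor consists of the triples whose two objects are compact.
So the first claim restates Lemma~\ref{lem:universal}, with the two components listed in the opposite order.
Compactness follows because finite limits commute with filtered colimits in $\catperf$.
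By Lemma~\ref{lem:universal}, gluing commutes with $- \otimes \cC$.
Hence the functor $\theta$ for $\Gl(g)$ is obtained by gluing the functors $\theta$ for $\cY_1$ and $\cY_2$, which proves the claim on dualizability.
Properness follows from \eqref{eq:homs}.
\end{proof}

\begin{lem}\label{lem:quotient}
Let $q_\ell \colon \cX_\ell \to \cY_\ell$ be Karoubi projections for $\ell = 1,2$.
Let $\psi$ be a bimodule from $\cX_2$ to $\cX_1$, and put $\phi := q_1\psi q_2^R$.
Then $q_1$, $q_2$ and the unit map $q_1\psi \to \phi q_2$ induce a Karoubi projection $\Gl(\psi) \to \Gl(\phi)$.
\end{lem}
\begin{proof}
A functor on $\Gl(\psi)$ which annihilates $i_1(\ker q_1)$ and $i_2(\ker q_2)$ is given by functors $f_\ell$ on $\cY_\ell$ and a map $f_1q_1\psi \to f_2q_2$.
By \eqref{eq:mate}, the latter is the same as a map $f_1\phi \to f_2$.
\end{proof}

The next construction turns two retractions onto a category into a Karoubi projection onto it.

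\begin{const}\label{const:join}
For $\ell = 1,2$, let $r_\ell \colon \cY_\ell \to \cD$ and $s_\ell \colon \cD \to \cY_\ell$ be functors with given equivalences $r_\ell s_\ell \simeq \id$.
The unit and counit provide maps
\[ \alpha \colon s_2^R \simeq r_2s_2s_2^R \to r_2, \qquad \beta \colon s_1 \to r_1^Rr_1s_1 \simeq r_1^R. \]
The \emph{join bimodule} $\phi$ from $\cY_2$ to $\cY_1$ is the pushout
\[\begin{tikzcd}
 s_1s_2^R \ar[r, "\beta s_2^R"] \ar[d, "s_1\alpha"'] & r_1^Rs_2^R \ar[d] \\
 s_1r_2 \ar[r] & \phi.
\end{tikzcd}\]
The counit $r_1r_1^R \to \id$ is a retraction of $r_1\beta$.
By cobase change, it induces a retraction $\mu \colon r_1\phi \to r_2$ of the map $r_2 \simeq r_1s_1r_2 \to r_1\phi$.
\end{const}

\begin{prop}\label{prop:join}
The triple $(r_1,r_2,\mu)$ defines a Karoubi projection $\Gl(\phi) \to \cD$.
\end{prop}
\begin{proof}
Let $f_\ell \colon \cY_\ell \to \cC$ be functors.
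By \eqref{eq:mate},
\[ \Map(f_1\phi,f_2) \simeq \Map(f_1,f_2s_2r_1) \times_{\Map(f_1s_1,f_2s_2)} \Map(f_1s_1r_2,f_2). \]
The triangle identities show that the two maps in this pullback are restriction along $s_1$ and $s_2$, respectively.
Hence a functor $\Gl(\phi) \to \cC$ is a tuple $(f_1,f_2,a,b,h)$ with
\[ a \colon f_1 \to f_2s_2r_1, \qquad b \colon f_1s_1r_2 \to f_2, \qquad h \colon as_1 \simeq bs_2. \]
Consider the tuple belonging to the identity of $\Gl(\phi)$.
Let $\Gl(\phi) \to \cQ$ be the Karoubi projection which annihilates the cofibers of all components of its $a$ and $b$.
Then $\Map(\cQ,\cC)$ is the space of tuples in which $a$ and $b$ are equivalences.

To compute this space, put $F := \Map(\cD,\cC)$ and $F_\ell := \Map(\cY_\ell,\cC)$.
We regard $F_\ell$ as a space over $F$ via $s_\ell^*$; it has the section $r_\ell^*$.
The triples consisting of $f_1$, $f_2$ and an equivalence $f_1s_1 \simeq f_2s_2$ form the space $F_1 \times_F F_2$.
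The triples $(f_1,f_2,a)$ with $a$ an equivalence form the space $F_2 \simeq F \times_F F_2$, and restriction of $a$ along $s_1$ is the map $r_1^* \times \id$ to $F_1 \times_F F_2$.
The same holds for $b$ with the indices exchanged.
Therefore
\[ \Map(\cQ,\cC) \simeq (F \times_F F_2) \times_{F_1 \times_F F_2} (F_1 \times_F F) \simeq F, \]
and this equivalence sends a tuple to $f_2s_2$.
By the Yoneda lemma, $i_2s_2$ induces an equivalence $\cD \to \cQ$.

For the triple $(r_1,r_2,\mu)$, the maps $a$ and $b$ are the identities of $r_1$ and $r_2$.
So the associated functor factors over $\cQ$.
The resulting functor $\cQ \to \cD$ is left inverse to $\cD \to \cQ$ because $r_2s_2 \simeq \id$, and hence it is an equivalence.
\end{proof}

\section{A finite model for the loop functor}\label{sec:loop}

We apply Proposition~\ref{prop:join} twice.
In both cases, $\cY_1$ and $\cY_2$ are quotients of categories with good finiteness properties, and the join bimodule has class zero in a suitable Grothendieck group.
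It can then be lifted by Lemma~\ref{lem:thomason}.

\subsection{A phantom with a retraction}

Let $\cD^+$ be the product of $13$ copies of $\one$, and let $d_0,\dots,d_{12}$ be its standard generators.
Put $V := \bbS \oplus \Sigma\bbS$ and
\[ z_0 := V \otimes \bigoplus_{i=0}^{12} d_i, \qquad z := V \otimes z_0, \qquad p_j := d_j \oplus z. \]
Note that $[p_j] = [d_j]$ in $K_0(\cD^+)$, and that every $d_i$ is a summand of $z$.

\begin{lem}\label{lem:triangle}
For $j \neq k$ there is a cofiber sequence $V \otimes p_j \to V \otimes p_k \to z$.
\end{lem}
\begin{proof}
We write finite sums of iterated suspensions of the $d_i$ as linear combinations of the $d_i$ whose coefficients are polynomials in $\Sigma$.
Then $V \otimes -$ is multiplication by $1+\Sigma$.
The expressions
\[ a := z_0 - d_k + d_j, \qquad a' := z_0 - \Sigma d_j + \Sigma d_k, \qquad c := \Sigma d_j + d_k + (1+\Sigma)z - z_0 \]
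have non-negative coefficients, so they define objects.
We have
\[ c + a = (1+\Sigma)p_j, \qquad c + a' = (1+\Sigma)p_k, \qquad a' + \Sigma a = z. \]
Hence $\id_c \oplus 0 \colon c \oplus a \to c \oplus a'$ is a map $V \otimes p_j \to V \otimes p_k$ with cofiber $z$.
\end{proof}

\begin{lem}\label{lem:directed}
Let $I \subseteq \{0,\dots,12\}$ have six elements.
There exist a dualizable category $\cX$, objects $P_j \in \cX$ for $j \in I$, a Karoubi projection $q \colon \cX \to \cY$, and functors $r \colon \cY \to \cD^+$ and $s \colon \cD^+ \to \cY$ with $rs \simeq \id$, such that:
\begin{enumerate}
 \item\label{it:basis} The $P_j$ induce an equivalence $\bigoplus_{j \in I} E(\one) \to E(\cX)$ for every localizing invariant $E$.
 \item\label{it:euler} $[rqP_j] = [d_j]$ and $\chi(P_j,P_k) = \delta_{jk}$ for all $j,k \in I$.
 \item\label{it:class} $[sd_j] = [qP_j]$ in $K_0(\cY)$ for all $j \in I$.
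\end{enumerate}
\end{lem}
\begin{proof}
After permuting the coordinates, we may assume $I = \{1,\dots,6\}$.
We take for $\cX$ the directed category on the sequence $p_1,\dots,p_6$, in the sense of Seidel \cite{Sei08}.
To be precise, start with $\cX_{(1)} := \one$ and $\rho_{(1)} := p_1 \colon \cX_{(1)} \to \cD^+$.
Given a dualizable category $\cX_{(k)}$ and $\rho_{(k)} \colon \cX_{(k)} \to \cD^+$, the object $\rho_{(k)}^Rp_{k+1}$ is compact, so it is a functor $\one \to \cX_{(k)}$.
Let $\cX_{(k+1)}$ be the gluing along this functor.
It is dualizable by Lemma~\ref{lem:finiteness}.
Define $\rho_{(k+1)}$ by the triple consisting of $\rho_{(k)}$, $p_{k+1}$ and the counit.

Put $\cX := \cX_{(6)}$ and $\rho := \rho_{(6)}$, and let $P_j$ be the generator of the $j$--th copy of $\one$.
Let $\cY := \Idem(\cX/\ker\rho)$, and factor $\rho$ as $rq$.
Property~\eqref{it:basis} follows from \eqref{eq:split}.
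We have $\rho P_j \simeq p_j$ and $\map(P_j,P_j) \simeq \bbS$.
For $j<k$, it follows from \eqref{eq:homs} that $\map(P_k,P_j) \simeq 0$ and that $\rho$ induces an equivalence $\map(P_j,P_k) \simeq \map(p_j,p_k)$.
This proves~\eqref{it:euler}.

Say that $x$ \emph{precedes} $x'$ if, for some $k$, the object $x$ lies in the thick subcategory generated by $P_1,\dots,P_k$ and $x'$ lies in the one generated by $P_{k+1},\dots,P_6$.
In this case every map $\rho x \to \rho x'$ lifts to a map $x \to x'$, uniquely up to homotopy.
For $k = 1,2,3$, lift the map from Lemma~\ref{lem:triangle} to $V \otimes P_{2k-1} \to V \otimes P_{2k}$, and let $b_k$ be the cofiber.
Then $[b_k] = 0$ in $K_0(\cX)$, and $b_k$ precedes $b_l$ for $k<l$.
Fix equivalences $\rho b_k \simeq z$.

To define $s$, it suffices to find objects $s_i \in \cY$ with $rs_i \simeq d_i$ for $0 \leq i \leq 12$.
For $1 \leq j \leq 4$, let $P_j'$ be the fiber of a map $P_j \to b_3$ lifting the projection $p_j \to z$.
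For $j = 5,6$, let $P_j'$ be the cofiber of a map $b_1 \to P_j$ lifting the inclusion $z \to p_j$.
In both cases $\rho P_j' \simeq d_j$ and $[P_j'] = [P_j]$.
So $s_j := qP_j'$ satisfies~\eqref{it:class}.

For the remaining indices we work in the homotopy categories.
For an endomorphism $e$ of $z$ and $k<l$, let $e_{kl} \colon b_k \to b_l$ be its lift.
Uniqueness of lifts gives $e'_{23}e_{12} = (e'e)_{13}$.
The maps $\id_{kl}$ have their cofibers in $\ker\rho$, so we can use them to identify $qb_1$, $qb_2$ and $qb_3$.
Under these identifications $q(e_{12}) = q(e_{13}) = q(e_{23})$.
Consequently, $e \mapsto q(e_{12})$ is a multiplicative map from the endomorphisms of $z$ to those of $qb_1$, and $r$ is left inverse to it.
Apply it to a projection of $z$ onto $d_i$.
The resulting idempotent of $qb_1$ splits, since the homotopy category of $\cY$ is idempotent complete \cite[Lemma~1.2.4.6]{HA}.
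Its image $s_i$ satisfies $rs_i \simeq d_i$.
\end{proof}

\begin{prop}\label{prop:phantom}
There exist a dualizable category $\cW$, a Karoubi projection $q \colon \cW \to \cR$, and functors $r \colon \cR \to \one$ and $s \colon \one \to \cR$ with $rs \simeq \id$, such that $E(\cW) \simeq 0$ for every localizing invariant $E$.
\end{prop}
\begin{proof}
Apply Lemma~\ref{lem:directed} to $I_1 = \{1,\dots,6\}$ and $I_2 = \{7,\dots,12\}$, and mark the resulting data with $\ell = 1,2$.
Write $r_{\ell,i} \colon \cY_\ell \to \one$ for the $i$--th component of $r_\ell$, and put $s_{\ell,i} := s_\ell d_i$.
Let $x^L_{\ell,i}, x^R_{\ell,i} \in \cX_\ell$ be the objects which Lemma~\ref{lem:adjoints} associates with $r_{\ell,i}$.
For $j \in I_\ell$ we have $\chi(x^L_{\ell,i},P_j) = \chi(P_j,x^R_{\ell,i}) = \delta_{ij}$.
The classes $[P_j]$ with $j \in I_\ell$ form an orthonormal basis of $K_0(\cX_\ell)$.
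Together with property~\eqref{it:class}, this gives
\begin{equation}\label{eq:classes}
 [q_\ell x^L_{\ell,i}] = [q_\ell x^R_{\ell,i}] =
 \begin{cases} [s_{\ell,i}] & \text{if } i \in I_\ell, \\ 0 & \text{otherwise.} \end{cases}
\end{equation}

Let $\cD$ be the factor of $\cD^+$ generated by $d_1,\dots,d_{12}$.
Composing $r_\ell$ with the projection and $s_\ell$ with the inclusion, we obtain two retractions onto $\cD$.
By Lemma~\ref{lem:adjoints}, their join bimodule $\phi$ is the pushout of a diagram
\[ \bigoplus_{i=1}^{12} s_{1,i} \boxtimes q_2x^L_{2,i} \longleftarrow \bigoplus_{i=1}^{12} s_{1,i} \boxtimes s_{2,i} \longrightarrow \bigoplus_{i=1}^{12} q_1x^R_{1,i} \boxtimes s_{2,i}. \]
In particular, $\phi$ is perfect.
By \eqref{eq:classes}, for each $i$ one of the two outer summands has the same class as the middle one, and the other has class zero.
So $[\phi] = 0$ in $K_0(\cY_1 \otimes \cY_2^\op)$.
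By Lemma~\ref{lem:thomason}, $\phi$ lifts along $q_1 \otimes q_2^\op$ to a perfect bimodule $\psi$ from $\cX_2$ to $\cX_1$.

Since $\cX_2$ is proper, $\psi$ is a functor, and $\Gl(\psi)$ is dualizable by Lemma~\ref{lem:finiteness}.
Lemma~\ref{lem:quotient} and Proposition~\ref{prop:join} give Karoubi projections
\[ \Gl(\psi) \to \Gl(\phi) \to \cD. \]
Let $\pi$ be their composite, put $\cW := \ker\pi$, and let $\cR$ be the kernel of the second functor.
The induced functor $q \colon \cW \to \cR$ is a pullback of the first one, so it is a Karoubi projection.
The right adjoint $\pi^R$ is fully faithful and preserves compact objects.
Hence $\fib(\id \to \pi^R\pi)$ is a retraction of $\Gl(\psi)$ onto $\cW$, and $\cW$ is dualizable.

By \eqref{eq:split} and property~\eqref{it:basis}, the objects $P_1,\dots,P_{12}$ identify $E(\Gl(\psi))$ with $E(\one)^{12}$.
Since $[\pi P_j] = [d_j]$, the map $E(\pi)$ is given by the identity matrix.
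Thus $E(\cW) \simeq 0$.

Finally, we use the index $0$.
The object $s := i_1(s_{1,0})$ of $\Gl(\phi)$ lies in $\cR$, because $d_0$ projects to zero in $\cD$.
The triple $(r_{1,0},0,0)$ defines a functor $\Gl(\phi) \to \one$ which sends $s$ to $\bbS$.
Let $r$ be its restriction to $\cR$.
\end{proof}

\subsection{The path object}

Let $\End(\cC)$ be the category of objects of $\cC$ equipped with an endomorphism.
It is the category of diagrams indexed by $\Delta^1/\partial\Delta^1$, so $\End(\cC) \simeq \Fun(\cT,\cC)$ for a compact category $\cT$.
Let $t \colon T \to T$ be the universal endomorphism in $\cT$, and put $\sigma := \fib(t)$.
Then $[\sigma] = 0$ in $K_0(\cT)$.

Every $\tau \in \cT$ defines an evaluation functor $\ev_\tau \colon \End(\cC) \to \cC$.
The functor $j \colon \cC \to \End(\cC)$, $c \mapsto (c,0)$, is a section of $\ev_T$.
Its right adjoint is $\ev_\sigma$, and the map $\ev_\sigma \simeq \ev_T\, j\, \ev_\sigma \to \ev_T$ given by the counit is induced by $\sigma \to T$.

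\begin{thm}\label{thm:path}
There exist a compact category $\cZ$ and an object $\zeta \in \cZ$ such that the following holds for every category $\cC$.
\begin{enumerate}
 \item The functor $\ev_\zeta \colon \Fun(\cZ,\cC) \to \cC$ is a Karoubi projection.
 \item $E(\Fun(\cZ,\cC)) \simeq 0$ for every localizing invariant $E$.
\end{enumerate}
Moreover, $\cZ^*$ is proper.
\end{thm}
\begin{proof}
Take $\cW$, $\cR$, $q$, $r$ and $s$ from Proposition~\ref{prop:phantom}, and let $x^L, x^R \in \cW$ be as in Lemma~\ref{lem:adjoints}.
We apply Construction~\ref{const:join} to the following two retractions onto $\cC$:
\begin{align*}
 \cY_1 &:= \cR \otimes \cC, & r_1 &:= r \otimes \cC, & s_1 &:= s \otimes \cC, \\
 \cY_2 &:= \cR \otimes \End(\cC), & r_2 &:= r \otimes \ev_T, & s_2 &:= s \otimes j.
\end{align*}
Denote the join bimodule by $\phi_\cC$.

We first describe $\phi_\cC$ by data which do not depend on $\cC$.
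For categories $\cY$ and $\cY'$, let $\Phi_\cC$ be the colimit-preserving functor from $\Ind(\cY \otimes (\cY')^\op \otimes \cT)$ to bimodules from $\cY' \otimes \End(\cC)$ to $\cY \otimes \cC$ which is given by
\[ \Phi_\cC(\gamma \boxtimes \tau) = \gamma \otimes \ev_\tau \]
for a bimodule $\gamma$ from $\cY'$ to $\cY$ and $\tau \in \cT$.
It is compatible with composing $\gamma$ with bimodules on either side.
Since $s_2^R \simeq s^R \otimes \ev_\sigma$, we have $\phi_\cC \simeq \Phi_\cC(\kappa)$, where $\kappa$ is the pushout of
\[ sr \boxtimes T \longleftarrow ss^R \boxtimes \sigma \longrightarrow r^Rs^R \boxtimes \sigma. \]
The maps are induced by $s^R \to r$, $\sigma \to T$ and $s \to r^R$.

The bimodules $sr \simeq s \boxtimes qx^L$, $ss^R \simeq s \boxtimes s$ and $r^Rs^R \simeq qx^R \boxtimes s$ are perfect.
So $\kappa$ lies in $\cR \otimes \cR^\op \otimes \cT$.
The first term of the diagram has class zero because $K_0(\cW) = 0$.
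The other two have class zero because $[\sigma] = 0$.
By Lemma~\ref{lem:thomason}, $\kappa$ lifts to an object $\tilde\kappa \in \cW \otimes \cW^\op \otimes \cT$.

Put $\psi_\cC := \Phi_\cC(\tilde\kappa)$, $q_1 := q \otimes \cC$ and $q_2 := q \otimes \End(\cC)$.
Then $q_1\psi_\cC q_2^R \simeq \phi_\cC$.
By Lemma~\ref{lem:quotient} and Proposition~\ref{prop:join}, we obtain a Karoubi projection
\[ \pi_\cC \colon \Gl(\psi_\cC) \to \cC. \]
It is given by $r_1q_1$, $r_2q_2$ and the composite $\mu_\cC \colon r_1q_1\psi_\cC \to r_1\phi_\cC q_2 \to r_2q_2$.

It remains to corepresent $\pi_\cC$.
Since $\cW$ is dualizable, we can identify
\[ \cW \otimes \cC \simeq \Fun(\cW^\op,\cC), \qquad \cW \otimes \End(\cC) \simeq \Fun(\cW^\op \otimes \cT,\cC). \]
Let $g \colon \cW^\op \to \cW^\op \otimes \cT$ be the functor $\theta(\tilde\kappa)$.
Under these identifications, $\Phi_\cC(\xi)$ is evaluation at $\xi$ for every $\xi \in \cW^\op \otimes \cT$, and $\psi_\cC$ is restriction along $g$.
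Put $\cZ := \Gl(g)$.
By Lemma~\ref{lem:finiteness}, $\cZ$ is compact and $\Fun(\cZ,\cC) \simeq \Gl(\psi_\cC)$.

The functors $r_1q_1$, $r_1q_1\psi_\cC$ and $r_2q_2$ are the evaluations at $x^L$, $g(x^L)$ and $x^L \boxtimes T$, respectively.
The two maps composing $\mu_\cC$ are images under $\Phi_\cC$ of maps which do not depend on $\cC$.
Indeed, the first comes from the unit $\id \to q^Rq$, and the second from the retraction $r\kappa \to r \boxtimes T$ induced by the counit $rr^R \to \id$.
Hence $\mu_\cC$ is evaluation at a morphism $m \colon g(x^L) \to x^L \boxtimes T$ in $\cW^\op \otimes \cT$ which does not depend on $\cC$.
Let $\zeta \in \cZ$ be the pushout of
\[ i_2(x^L) \longleftarrow i_1g(x^L) \xrightarrow{\ i_1m\ } i_1(x^L \boxtimes T), \]
where the left map comes from the canonical transformation $i_1g \to i_2$.
The formula in Lemma~\ref{lem:universal} shows that $\pi_\cC \simeq \ev_\zeta$.
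This proves the first assertion.

By \eqref{eq:split} we have $E(\Fun(\cZ,\cC)) \simeq E(\cW \otimes \cC) \oplus E(\cW \otimes \End(\cC))$.
Both summands vanish by Proposition~\ref{prop:phantom}, applied to the invariants $E(- \otimes \cC)$ and $E(- \otimes \End(\cC))$.
Finally, $\cZ^*$ is glued from the proper categories $\cW$ and $\cW \otimes \End(\one)$ along a functor, so it is proper.
\end{proof}

\begin{defn}
Let $f \colon \cB \to \cA$ be a functor between compact categories.
Its \emph{cone} $\Cone(f)$ is the pushout in $\catperf$ of
\[ \cA \xleftarrow{\ f\ } \cB \xrightarrow{\ \zeta \boxtimes -\ } \cZ \otimes \cB. \]
It is again compact.
\end{defn}

\begin{lem}\label{lem:cone}
For every localizing invariant $E$ there is a map of fiber sequences, natural in $\cC$:
\[\begin{tikzcd}[column sep=2em]
 E(\Cone(f)^* \otimes \cC) \ar[r] \ar[d, "\theta"] & E(\cA^* \otimes \cC) \ar[r, "f^*"] \ar[d, "\theta"] & E(\cB^* \otimes \cC) \ar[d, "\theta"] \\
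 E(\Fun(\Cone(f),\cC)) \ar[r] & E(\Fun(\cA,\cC)) \ar[r, "f^*"] & E(\Fun(\cB,\cC)).
\end{tikzcd}\]
\end{lem}
\begin{proof}
The category $\Fun(\Cone(f),\cC)$ is the pullback of $f^*$ and the Karoubi projection $\ev_\zeta \colon \Fun(\cZ,\Fun(\cB,\cC)) \to \Fun(\cB,\cC)$.
The invariant $E$ preserves this pullback and vanishes on the source of $\ev_\zeta$.
This gives the lower row.
The upper row is the lower row for the category $\one$ and the invariant $E(- \otimes \cC)$.
The rows are compatible because $\theta$ is natural in its first variable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $n \geq 0$]
Put $\cA_1 := \Cone(\one \to 0)$, which is the quotient of $\cZ$ by $\zeta$.
Lemma~\ref{lem:cone} gives $E(\Fun(\cA_1,\cC)) \simeq \Omega E(\cC)$.
For general $n \geq 0$, take $\cA_n := \cA_1^{\otimes n}$.
\end{proof}

\section{Dualizable motives and negative shifts}\label{sec:models}

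For an object $e \in \cB^* \otimes \cA$, write $\bar e := \theta(e) \colon \cB \to \cA$.
This functor and the restriction $\bar e^* \colon \cA^* \to \cB^*$ are the composites
\begin{equation}\label{eq:zigzag}
\begin{gathered}
 \cB \xrightarrow{\ - \boxtimes e\ } \cB \otimes \cB^* \otimes \cA \xrightarrow{\ \ev \otimes \cA\ } \cA, \\
 \cA^* \xrightarrow{\ e \boxtimes -\ } \cB^* \otimes \cA \otimes \cA^* \xrightarrow{\ \cB^* \otimes \ev\ } \cB^*.
\end{gathered}
\end{equation}

\begin{prop}\label{prop:closure}
If $\cA$ is a finite model for $M$, then $M$ is dualizable, and evaluation exhibits $\uloc(\cA)$ as its dual.
The class $\mfin$ contains $0$ and $\bbI$, and it is closed under direct sums, fibers and tensor products.
\end{prop}
\begin{proof}
Since $\theta \colon \cA^* \otimes \cA \to \Fun(\cA,\cA)$ is an isomorphism on $K_0$, there is an object $e$ with $[\bar e] = [\id_\cA]$.
By \eqref{eq:zigzag} and additivity, $\uloc(e)$ and $\uloc(\ev)$ satisfy both triangle identities.
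This proves the first claim.

The categories $0$ and $\one$ are finite models for $0$ and $\bbI$.
Let $\cA$ and $\cB$ be finite models for $M$ and $N$.
Then $\cA \times \cB$ is a finite model for $M \oplus N$.
The invariant $\uloc$ inverts both functors in
\[ \cA^* \otimes \cB^* \otimes \cC \to \cA^* \otimes \Fun(\cB,\cC) \to \Fun(\cA \otimes \cB,\cC). \]
Comparing with the case $\cC = \one$, we see that $\cA \otimes \cB$ is a finite model for $M \otimes N$.

By duality, a morphism $M \to N$ corresponds to a morphism $\bbI \to \uloc(\cB^* \otimes \cA)$.
This is represented by an object $e \in \cB^* \otimes \cA$, and \eqref{eq:zigzag} shows that $\uloc(\bar e^*)$ is the given morphism.
By Lemma~\ref{lem:cone}, $\Cone(\bar e)$ is a finite model for its fiber.
\end{proof}

The next lemma produces finite models from arbitrary compact categories.
It is analogous to the fact that the identity minus an operator of finite rank is Fredholm.

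\begin{lem}\label{lem:fredholm}
Let $\cA$ be compact and let $e \in \cA^* \otimes \cA$.
Then $\Cone(\id_\cA \oplus \Sigma\bar e)$ is a finite model for the fiber of $1 - \uloc(\bar e^*) \colon \uloc(\cA^*) \to \uloc(\cA^*)$.
\end{lem}
\begin{proof}
Define $\lambda \colon \Fun(\cA,\cC) \to \cA^* \otimes \cC$ by $\lambda(f) := (\cA^* \otimes f)(e)$.
Naturality of $\theta$ shows that $\theta\lambda$ is restriction along $\bar e$, and \eqref{eq:zigzag} shows that $\lambda\theta \simeq \bar e^* \otimes \cC$.
Apply Lemma~\ref{lem:cone} to $\id_\cA \oplus \Sigma\bar e$ and $E = \uloc$.
The right-hand maps in the two rows are then homotopic to $1-\lambda\theta$ and $1-\theta\lambda$.

Now apply $\pi_*\map(N,-)$ for an arbitrary motive $N$.
For homomorphisms of abelian groups $\theta \colon G \to H$ and $\lambda \colon H \to G$, the map $\theta$ induces isomorphisms from the kernel and cokernel of $1-\lambda\theta$ to those of $1-\theta\lambda$, with inverses induced by $\lambda$.
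By the five lemma, the left vertical map in Lemma~\ref{lem:cone} is an equivalence.
The upper row for $\cC = \one$ identifies the motive.
\end{proof}

\begin{lem}\label{lem:proper-motive}
Every motive $N$ is of the form $\uloc(\cS)$ for a proper category $\cS$.
\end{lem}
\begin{proof}
By Theorem~\ref{thm:uloc}, there is a category $\cD$ with $\uloc(\cD) \simeq \Sigma N$.
For a small $\infty$--category $J$, let $\one[J]$ be the category of compact objects in the $\infty$--category of all functors $J^\op \to \Sp$.
Exact functors out of $\one[J]$ correspond to arbitrary functors out of $J$.

Every small $\infty$--category is a localization of a poset \cite[Tag~02MD]{Ker}.
Choose such a poset $J$ for $\cD$, and consider the functors
\[ \one[J] \to \one[\cD] \to \cD. \]
The first is initial among functors annihilating the cofibers of the inverted arrows.
The second is initial among functors annihilating the generator which belongs to $0 \in \cD$ and the total cofibers of the squares which belong to pushouts in $\cD$.
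So both are Karoubi projections.
The mapping spectra between the generators of $\one[J]$ are $\bbS$ or $0$, so $\one[J]$ is proper.

By Theorem~\ref{thm:path}, the composite $\cZ^* \otimes \one[J] \to \one[J] \to \cD$ is a Karoubi projection whose source is proper and has trivial motive.
Let $\cS$ be its kernel.
\end{proof}

In the terminology of \cite{Efi25}, the following lemma says that proper categories are nuclear, which is proved there in greater generality.
Its first step is the observation of To\"en--Vaqui\'e \cite{TV07} that compact categories are smooth.

\begin{lem}\label{lem:nuclear}
If $\cA$ is compact and $\cS$ is proper, then $\theta \colon \cA^* \otimes \cS \to \Fun(\cA,\cS)$ is essentially surjective.
\end{lem}
\begin{proof}
For a bimodule $\phi$ from $\cA$ to itself, consider the functor $\Gl(\phi) \to \cA \times \cA$ which sends $(y_1,y_2,m)$ to $(\fib(m),y_2)$.
The space of lifts of the diagonal $\cA \to \cA \times \cA$ along this functor is $\Map(\id,\phi)$.
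By Lemma~\ref{lem:universal}, $\Gl(-)$ preserves filtered colimits.
Since $\cA$ is compact, so does $\Map(\id,-)$.
Thus the identity bimodule of $\cA$ is perfect.

It follows that every functor $f \colon \cA \to \cS$ is a perfect bimodule, being the image of the identity under $f \otimes \cA^\op$.
So $\Fun(\cA,\cS)$ is a full subcategory of $\cS \otimes \cA^\op$.
In the same way $\cA^*$ is a full subcategory of $\cA^\op$, and $\theta$ is the induced inclusion of $\cS \otimes \cA^*$.

The identity bimodule of $\cS$ lies in the localizing subcategory generated by the bimodules $x \boxtimes x'$ with $x,x' \in \cS$.
The composite $(x \boxtimes x') \circ f \simeq \map(x',f(-)) \otimes x$ lies in $\cS \otimes \cA^*$, because $\cS$ is proper.
Hence $f$ lies in $\Ind(\cS \otimes \cA^*)$.
Since it is compact in $\Ind(\cS \otimes \cA^\op)$, it lies in $\cS \otimes \cA^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:models}]
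Let $M$ be dualizable with dual $N$.
Then $N$ is compact because $\bbI$ is.
By Lemma~\ref{lem:proper-motive}, we may write $N = \uloc(\cS)$ with $\cS$ proper.
Since $\cS$ is a filtered colimit of compact categories, there are a compact category $\cA$, a functor $g \colon \cA \to \cS$ and a morphism $\iota \colon N \to \uloc(\cA)$ with $\uloc(g)\iota \simeq \id$.
By Lemma~\ref{lem:nuclear}, $g \simeq \bar\tau$ for some $\tau \in \cA^* \otimes \cS$.

Let $v \colon M \to \uloc(\cA^*)$ and $w \colon \uloc(\cA^*) \to M$ correspond under duality to
\[ \bbI \xrightarrow{\ \tau\ } \uloc(\cA^*) \otimes N \quad\text{and}\quad N \otimes \uloc(\cA^*) \xrightarrow{\ \iota \otimes 1\ } \uloc(\cA) \otimes \uloc(\cA^*) \xrightarrow{\ \ev\ } \bbI, \]
respectively.
By the first line of \eqref{eq:zigzag}, $wv$ is the dual of $\uloc(\bar\tau)\iota$, so $wv \simeq \id_M$.
Choose an object $e \in \cA^* \otimes \cA$ which represents the morphism
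\[ (1 \otimes \iota)\uloc(\tau) \colon \bbI \to \uloc(\cA^*) \otimes \uloc(\cA). \]
By the second line of \eqref{eq:zigzag}, $\uloc(\bar e^*) \simeq vw$.
This is the projection onto a summand equivalent to $M$, so the fiber of $1-vw$ is $M \oplus \Omega M$.
By Lemma~\ref{lem:fredholm}, this motive has a finite model.

In view of Proposition~\ref{prop:closure}, it remains to show that $\mfin$ is closed under suspension.
If $M \in \mfin$, then $\Sigma M$ is dualizable, so $\Sigma M \oplus M \in \mfin$ by the above.
Now $\Sigma M$ is the fiber of the projection $\Sigma M \oplus M \to M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $n<0$]
Let $\cA_{-1}$ be a finite model for $\Sigma\bbI$.
By Lemma~\ref{lem:cone}, $\cA_1$ is a finite model for $\Omega\bbI$.
Hence $\cA := \cA_1 \otimes \cA_{-1}$ is a finite model for $\bbI$.
Choose $y \in \cA^*$ such that $\uloc(y) \colon \bbI \to \uloc(\cA^*)$ is an equivalence.
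Then $\uloc$ inverts the natural functor
\[ y_\cC \colon \cC \to \Fun(\cA,\cC), \qquad c \mapsto y(-) \otimes c. \]
We claim that every localizing invariant $E$ inverts it.

Since $y_\cA$ is an isomorphism on $K_0$, there is an object $x \in \cA$ with $[y_\cA(x)] = [\id_\cA]$.
The composite $y_\cC \circ \ev_x$ is restriction along $y_\cA(x)$.
So $E(y_\cC)E(\ev_x) \simeq \id$ by additivity.
The other composite $\ev_x \circ y_\cC$ is given by tensoring with the finite spectrum $y(x)$.
For $E = \uloc$ and $\cC = \one$, the map $E(y_\cC)$ is invertible, so its right inverse $E(\ev_x)$ is also a left inverse.
Hence $[y(x)] = 1$ in $K_0(\one)$, and $E(\ev_x)E(y_\cC) \simeq \id$ for all $E$ and $\cC$.
This proves the claim.

We obtain natural equivalences
\[ E(\cC) \simeq E(\Fun(\cA_1,\Fun(\cA_{-1},\cC))) \simeq \Omega E(\Fun(\cA_{-1},\cC)). \]
This settles the case $n=-1$.
In general, take $\cA_n := \cA_{-1}^{\otimes(-n)}$.
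\end{proof}

\begin{rem}\label{rem:wall}
Let $\mdbl$ be the category of dualizable motives.
By Theorem~\ref{thm:models}, $\mfin$ is a dense stable subcategory of $\mdbl$.
By Thomason's theorem, a dualizable motive therefore has a finite model if and only if its class in $K_0(\mdbl)/K_0(\mfin)$ vanishes.
This class is analogous to Wall's finiteness obstruction, and the passage to $M \oplus \Omega M$ is analogous to Mather's trick of taking the product with a circle.
The obstruction vanishes for the motive of a dualizable category $\cB$, since $\cB^\op$ is a finite model for $\uloc(\cB)$.
We have not been able to decide whether it vanishes for all dualizable motives.
\end{rem}

\section{Generators, relations and infinite products}\label{sec:consequences}

\begin{proof}[Proof of Corollary~\ref{cor:presentation}]
Apply Theorem~\ref{thm:main} to $E = \bfK$ and take $\pi_0$.
Since $\Fun(\cA_n,\cC)$ is idempotent complete, this gives a natural isomorphism $K_0(\Fun(\cA_n,\cC)) \cong K_n(\cC)$.
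Let $\xi_n$ be the image of $[\id_{\cA_n}]$.
By naturality, the class $[f] = f_*[\id_{\cA_n}]$ is sent to $f_*\xi_n$.
\end{proof}

\begin{rem}
Since $\Fun(\cA_n,-)$ preserves limits, every diagram $\{\cC_i\}$ in $\catperf$ satisfies
\[ K_n(\lim\nolimits_i \cC_i) \cong K_0(\lim\nolimits_i \Fun(\cA_n,\cC_i)). \]
In particular, the fact that $\bfK$ preserves infinite products \cite[Theorem~1.3]{KW} follows in all degrees at once from the elementary case of $K_0$ \cite[Lemma~5.1]{KW}.
That theorem has since been extended to $\uloc$ itself, by Ramzi--Sosnilo--Winges \cite{RSW25} for countable products and by Efimov \cite{Efi25} in general.
\end{rem}

We conclude by showing that compactness cannot be replaced by dualizability in Theorem~\ref{thm:main}.

\begin{prop}\label{prop:optimal}
If $\cA$ is dualizable and $\uloc(\Fun(\cA,\one)) \simeq \Omega^n\bbI$, then $n=0$.
\end{prop}
\begin{proof}
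By assumption $\uloc(\cA^\op) \simeq \Omega^n\bbI$, and so its dual $\uloc(\cA)$ is $\Sigma^n\bbI$.
Passing to opposite categories is an autoequivalence of $\catperf$ which preserves exact sequences and fixes $\one$.
It therefore induces an exact autoequivalence of $\mloc$ which fixes $\bbI$ and sends $\uloc(\cA^\op)$ to $\uloc(\cA)$.
Hence $\Omega^n\bbI \simeq \Sigma^n\bbI$, and consequently $\Omega^n\bfK(\one) \simeq \Sigma^n\bfK(\one)$.
The spectrum $\bfK(\one)$ is connective with $\pi_0 \cong \bbZ$ \cite[Theorem~9.53]{BGT13}, so $n=0$.
\end{proof}

\end{document}
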